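\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\disc}{\mathbb{D}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\Hil}{\mathfrak{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\title{Rotating Capillary Waves on a 2D Droplet Continue to Self-Contact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We follow to its end each curve of rotating capillary waves that bifurcates from a circular droplet of irrotational fluid. For every number of lobes $n\ge2$ we show that the curve is not a loop, that the speed, perimeter and curvature stay bounded along it when the area is fixed, and that it terminates in a profile which touches itself. Either adjacent lobes meet and trap air bubbles, or the droplet pinches into several pieces. Pinching occurs for $n=2,3$, and bubbles form for $n\ge250$. The main tool is a nodal property that survives surface tension: half of each lobe has curvature of one sign in a hyperbolic metric.
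\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with waves of large amplitude on a planar droplet of incompressible, irrotational fluid held together by surface tension. A wave that rotates with constant angular speed $c$ consists of a bounded simply connected domain $\CD$ with boundary $\CS$, a velocity potential $\varphi$ and a Bernoulli constant $Q$ satisfying
\begin{align}
\Delta\varphi&=0\quad\text{in }\CD,\label{B1}\\
(\nabla\varphi-c\,(-y,x))\cdot\nu&=0\quad\text{on }\CS,\label{B2}\\
-c\,(-y,x)\cdot\nabla\varphi+\tfrac12|\nabla\varphi|^2+\sigma\kappa&=Q\quad\text{on }\CS.\label{B3}
\end{align}
Here $\sigma>0$ is the coefficient of surface tension, $\nu$ is the outward unit normal, and the curvature $\kappa$ is positive on circles. We write $z=x+iy=re^{i\theta}$. Let $u$ be the torsion function of $\CD$, that is,
\begin{equation}\label{torsion}
-\Delta u=2\ \text{ in }\CD,\qquad u=0\ \text{ on }\CS,
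\end{equation}
and put $q=|\nabla u|$. Equations \eqref{B1} and \eqref{B2} are solved by $\nabla\varphi=c\,(-y-u_y,\,x+u_x)$, and \eqref{B3} becomes
\begin{equation}\label{main}
\kappa=b+\frac\lambda2\,(r^2-q^2)\ \text{ on }\CS,\qquad \lambda=\frac{c^2}\sigma,\quad b=\frac Q\sigma .
\end{equation}
The problem is invariant under the scaling $(\CD,b,\lambda)\mapsto(\mu\CD,\mu^{-1}b,\mu^{-3}\lambda)$. Discs centered at the origin are solutions for every $c$.

For gravity waves on a fluid layer, a global bifurcation curve is shown not to close up by proving that the profile stays monotone between crest and trough; see \cite{KN,BT,CSV}. With surface tension this argument breaks down, because the curvature and the velocity enter the linearized boundary condition with competing signs. Pure capillary waves on deep water are an exception. Crapper \cite{Cr} found them explicitly, they are unique under a positivity condition \cite{Ok}, and they end in a wave that traps bubbles.

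No such formula is known for the droplet. Dyachenko \cite{Dy} and Chernyavsky--Dyachenko \cite{CD} computed its rotating waves. The computations in \cite{CD} show waves with many lobes approaching self-contact as Crapper's do, and they leave open whether there is a limiting wave with few lobes and what it looks like. For rigorous results at small amplitude, see also \cite{LS1,LS2} and, in three dimensions, \cite{BJL}.

Moon and Wu \cite{MW} proved the first global result. They fix $b=1$ and construct, for $m\ge2$ and $k\ge1$, a curve of $m$-fold symmetric solutions that leaves the unit disc at $\lambda=mk-\frac1{mk}$. Their Theorem 1.1 offers three alternatives: the $C^1$ norm of the conformal parametrization of $\CS$ blows up, its chord-arc constant blows up, or the curve is a closed loop. Recently Zhang, Zhang and Zhu \cite{ZZZ} fixed the area instead and allowed vorticity. For irrotational flow they show that the curve cannot meet the disc at a second speed, and that the connected component containing it is not compact. They also sharpen the blow-up alternative, and obtain self-contact if the speed and $\log|Z'|$ are assumed bounded while the chord-arc condition degenerates, $Z$ being the Riemann map. They leave open whether the irrotational curve can be a loop \cite[Remark 1.1]{ZZZ}, and they prove that loops do occur for certain constant vorticities. For rigidly rotating drops, where $q$ is absent from \eqref{main} and the problem is an ODE, they follow the curves to self-contact.

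We exclude the loop and every blow-up of the speed or the curvature, and we describe the limiting profile, for every mode and with no further hypothesis. For $n\ge2$, call $\{\theta=2j\pi/n\}$ the \emph{crest rays} and $\{\theta=(2j+1)\pi/n\}$ the \emph{trough rays}. Since only $c^2$ enters \eqref{main}, we take $c>0$.

\begin{thm}\label{thm:main}
Let $\sigma>0$ and let $n\ge2$ be an integer. There are $t_*\in(0,\infty]$ and a continuous curve $(\CD(t),c(t),Q(t))$, $0\le t<t_*$, of solutions of \eqref{B1}--\eqref{B3}, locally real analytic after reparametrization, that bifurcates from the unit disc at $c(0)=\sqrt{\sigma(n-1/n)}$. Each $\CD(t)$ has area $\pi$, is bounded by a smooth simple curve $\CS(t)$, and is invariant under $z\mapsto e^{2\pi i/n}z$ and $z\mapsto\bar z$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item \emph{No loop.} For every $t>0$, the radius $r$ is strictly decreasing along $\CS(t)$ from the ray $\theta=0$ to the ray $\theta=\pi/n$. In particular the droplet has exactly $n$ lobes, and the curve never returns to a disc.
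\item \emph{No blow-up.} The quantities $c$, $1/c$, $|Q|$, $\sup|\nabla\varphi|$, the perimeter, the curvature and its arclength derivative are bounded uniformly in $t$.
\item \emph{Self-contact.} One of the following occurs.
\begin{enumerate}[label=(\alph*)]
\item \emph{Bubbles.} We have $t_*<\infty$, and as $t\uparrow t_*$ the boundary converges in $C^\infty$ to a regular closed curve that touches itself on each trough ray and nowhere else. The fluid stays connected and traps at least $n$ air bubbles.
\item \emph{Pinching.} We have $t_*=\infty$, and every sequence $t_j\to\infty$ has a subsequence along which $\CS(t_j)$, parametrized with constant speed, converges in $C^{2,\beta}$ for all $\beta<1$ to a regular closed curve that touches itself at exactly one point of each crest ray. If $n=2$, this point is the origin and the fluid is split into two lobes. If $n\ge3$, it is not the origin and the fluid is split into $n$ lobes and a core with concave sides.
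\end{enumerate}
In both cases the limit solves \eqref{torsion}--\eqref{main} with $0<\lambda<\infty$.
\item Pinching occurs for $n=2$ and $n=3$. Bubbles occur for all $n\ge250$.
\end{enumerate}
\end{thm}

This also decides among the three alternatives of Moon and Wu.

\begin{cor}\label{cor:MW}
For all $m\ge2$ and $k\ge1$, the curve of \cite[Theorem 1.1]{MW} is not a loop, every $C^j$ norm of the conformal parametrization is bounded along it, and the chord-arc constant blows up. At each end of the curve, either the droplets converge to a profile with bubbles, or they shrink to a point while $|c|\to\infty$. The latter happens when $mk\in\{2,3\}$.
\end{cor}

\begin{rmk}
\begin{enumerate}
\item The shrinking in Corollary \ref{cor:MW} is caused by the normalization $b=1$. It takes place when the Bernoulli constant of the curve in Theorem \ref{thm:main} reaches zero, which it always does before pinching.
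\item For $4\le n<250$ we do not decide between (a) and (b). In case (b) we do not prove that the limit is independent of the subsequence, nor do we exclude simultaneous contacts on the trough rays.
\end{enumerate}
\end{rmk}

The proof rests on the quantity $N=\nu_y-\kappa y$ on the arc of $\CS$ joining the crest on the positive $x$-axis to the next trough. Up to sign, $N$ is the geodesic curvature of this arc in the Poincar\'e half-plane. The inequality $N\ge0$ forces each point of the arc to be touched by an inscribed disc centered on the $x$-axis, but it allows overhanging lobes and thin necks. To propagate it, we introduce a function $W$ by
\[
\nabla W=y\,\nabla P+u_y\nabla u,\qquad P=\tfrac12q^2+2u,
\]
where $P$ is Payne's function for the torsion problem \cite{Pa}. It turns out that $W$ obeys a maximum principle and has normal derivative $q^2N$, so that $N\ge0$ implies $W\ge0$. The Bernoulli condition then gives back $N>0$. The general scheme of continuing inside a cone is that of \cite{KN,BT,CSV}. A related use of the boundary curvature to control $q$, in convex domains, is due to Kawohl \cite{Ka}.

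Sections \ref{sec:conf} and \ref{sec:loc} set up the problem and the analytic continuation. Section \ref{sec:nodal} contains the nodal analysis, and Section \ref{sec:est} the a priori estimates. In Section \ref{sec:glob} we prove parts (i)--(iii) of Theorem \ref{thm:main} and the corollary. Part (iv) is proved in Section \ref{sec:type}.

\section{Conformal Coordinates}\label{sec:conf}

Fix $n\ge2$ and $\beta\in(0,1)$, and put $\gamma=\pi/n$. As in \cite{ZZZ}, we use $\log|Z'|$ as the unknown and eliminate $b$ by averaging. We normalize $Z'(0)=1$ and restore the area by scaling at the end.

Let $w=e^{i\alpha}$ on $\T=\partial\disc$, let $\Hil$ be the Hilbert transform on $\T$, and let $|D|=\Hil\partial_\alpha$. Denote by $X^j$ the space of real, even, $2\gamma$-periodic functions in $C^{j,\beta}(\T)$ with mean zero. Given $\tau\in X^1$, let $Z$ be the holomorphic function on $\disc$ with
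\[
Z(0)=0,\qquad Z'=\exp(\tau+i\Hil\tau)\ \text{ on }\T .
\]
Then $Z'(0)=1$, $Z'$ has no zeros in $\overline\disc$, and $Z$ commutes with conjugation and with rotation by $2\gamma$. We call $\tau$ \emph{embedded} if $Z$ is injective on $\T$. This is an open condition, and by the argument principle it makes $Z$ a diffeomorphism of $\overline\disc$ onto the closure of $\CD=Z(\disc)$.

The normal is $\nu=e^{i\psi}$ with $\psi=\alpha+\Hil\tau$, and $u\circ Z+\frac12|Z|^2$ is harmonic. Hence on $\T$
\begin{equation}\label{kq}
\kappa=e^{-\tau}(1+|D|\tau),\qquad q=e^{-\tau}\Big(\operatorname{Re}(wZ'\overline Z)-\tfrac12|D|\,|Z|^2\Big).
\end{equation}
We take these formulas as definitions when $\tau$ is not embedded. Equation \eqref{main} now reads
\[
\F(\tau,\lambda):=1+|D|\tau-e^\tau\Big(b+\frac\lambda2\,(|Z|^2-q^2)\Big)=0,
\]
where $b=b(\tau,\lambda)$ is the unique constant for which $\F$ has mean zero.

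\begin{lemma}\label{lem:F}
The map $\F:X^3\times\R\to X^2$ is real analytic, and $D_\tau\F$ is everywhere Fredholm of index zero. A set of zeros of $\F$ that is bounded in $X^1\times\R$ is bounded in $X^j\times\R$ for every $j$. In particular, zeros are smooth and closed bounded sets of zeros are compact.
\end{lemma}

\begin{proof}
For $j\ge1$, the maps $\tau\mapsto Z\in C^{j+1,\beta}$ and $\tau\mapsto q\in C^{j,\beta}$ are analytic on $X^j$ and bounded on bounded sets. So the same is true of $\F-|D|\tau$ as a map from $X^j\times\R$ to $X^j$. The claims follow because $|D|:X^{j+1}\to X^j$ is an isomorphism and $X^{j+1}$ embeds compactly in $X^j$.
\end{proof}

\section{Local Bifurcation and Analytic Continuation}\label{sec:loc}

We have $\F(0,\lambda)=0$ and $b(0,\lambda)=1$. Let $j\in n\N$ and $\tau=a\cos j\alpha$. To first order in $a$, we have $Z=w+\frac a{j+1}w^{j+1}$, and \eqref{kq} gives
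\begin{equation}\label{lin}
\kappa=1+a(j-1)\cos j\alpha,\qquad \tfrac12(|Z|^2-q^2)=\frac{aj}{j+1}\cos j\alpha .
\end{equation}
Therefore
\[
D_\tau\F(0,\lambda)\cos j\alpha=\frac j{j+1}(\lambda_j-\lambda)\cos j\alpha,\qquad\lambda_j=j-\frac1j .
\]
There is no bifurcation unless $\lambda=\lambda_j$ for some $j\in n\N$. At $\lambda_j$ the kernel is simple and the transversality condition holds. By the Crandall--Rabinowitz theorem \cite[Theorem 8.3.1]{BT}, the zeros with $\tau\ne0$ near $(0,\lambda_j)$ are the points with $a\neq0$ on an analytic curve
\begin{equation}\label{local}
\tau=a\cos j\alpha+O(a^2)\ \text{ in }X^3,\qquad\lambda=\lambda_j+O(a).
\end{equation}

In view of Lemma \ref{lem:F}, the global theorem of Dancer and Buffoni--Toland \cite[Theorem 9.1.1]{BT} applies on the whole space $X^3\times\R$. It yields the following.

\begin{thm}\label{thm:BT}
There is a continuous curve $(\tau(t),\lambda(t))$, $t\ge0$, of zeros of $\F$, with an analytic reparametrization near each point, such that:
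\begin{enumerate}
\item for small $t$ it is the curve \eqref{local} with $j=n$ and $a\ge0$;
\item either $\|\tau(t)\|_{X^3}+|\lambda(t)|\to\infty$ as $t\to\infty$, or the curve is periodic;
\item there is a set $\mathcal E\subset[0,\infty)$ without accumulation points such that, if the curve takes the same value at $t'\notin\mathcal E$ and at $t''>t'$, then it is periodic with period $t''-t'$.
\end{enumerate}
\end{thm}

The statement in \cite{BT} assumes that the parameter is not constant on the local curve. If necessary, this can be arranged by using $\lambda+\int_\T\tau\cos n\alpha\,d\alpha$ as the parameter, which changes neither the trivial solutions nor the linearization at them.

We define $t_*\in(0,\infty]$ to be the first $t$ at which $\tau(t)$ is not embedded, with $t_*=\infty$ if there is none.

\section{Nodal Analysis}\label{sec:nodal}

Consider an embedded solution. Since $Z$ is injective and commutes with the symmetries, it maps the sector $\{0<\arg w<\gamma\}$ of $\disc$ onto
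\[
\Omega=\CD\cap\{0<\theta<\gamma\}.
\]
The boundary of $\Omega$ consists of two segments $L_0=[0,R]$ and $L_\gamma=[0,\rho e^{i\gamma}]$ and an arc $\Gamma\subset\CS$. We parametrize $\Gamma$ by arclength $s\in[0,\ell]$, from the crest $R$ to the trough $\rho e^{i\gamma}$. Then
\[
x_s=-\sin\psi,\quad y_s=\cos\psi,\quad\psi_s=\kappa,\quad\psi(0)=0,\quad\psi(\ell)=\gamma,
\]
and $y>0$ on $(0,\ell]$. Define
\begin{equation}\label{N}
N=\sin\psi-\kappa y,\qquad\text{so that}\qquad N(0)=0,\quad N_s=-y\kappa_s .
\end{equation}
We call a solution \emph{nodal} if it is embedded, $\lambda>0$, $N\ge0$ on $\Gamma$, and $N\not\equiv0$.

\subsection{Geometry of Nodal Solutions}

\begin{lemma}\label{lem:geo}
A nodal solution has the following properties.
\begin{enumerate}
\item $0<\psi<\pi$ on $(0,\ell]$. Thus $\Gamma$ is a graph $y=h(x)$, and $\Omega$ is the region between $L_0$ and $L_\gamma\cup\Gamma$.
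\item Let $d=y/\sin\psi$, so that $\xi=z-d\nu$ is real. Then $\xi$ is nonincreasing, $\xi(0)>0=\xi(\ell)$, and $rr_s=-\xi\sin\psi\le0$. Also $d(0)=1/\kappa(0)$ and $d(\ell)=\rho$.
\item For each $s$, the disc with center $\xi(s)$ and radius $d(s)$ lies in $\CD$, and $q(s)\ge d(s)$.
\item $\ell\le\pi R/2$.
\item $-u_y\ge y$ in $\overline\Omega$. In particular $q\ge y$ there.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\psi_s\le\sin\psi/y$ on $(0,\ell]$. By Gronwall's inequality, $\psi$ cannot reach $\pi$ from below. For the same reason, if $\psi\le0$ at some $s>0$, then $\psi\le0$ from there on, contrary to $\psi(\ell)=\gamma$.

(2) Differentiating $\xi=x-y\cot\psi$ gives $\xi_s=-N/\sin^2\psi$. Clearly $\xi(\ell)=0$ and $rr_s=y\cos\psi-x\sin\psi=-\xi\sin\psi$. So $r$ is largest at the crest, whence $\kappa(0)\ge1/R$ and $d\to1/\kappa(0)$ as $s\to0$. Since $N\not\equiv0$, we have $\xi(0)>0$.

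(3) Fix $s_0$ and let $\xi_0=\xi(s_0)\in[0,R)$. Since $\frac12\partial_s|z-\xi_0|^2=(\xi_0-\xi)\sin\psi$, the point $z(s_0)$ minimizes the distance from $\xi_0$ to $\Gamma$. The images of a point of $\Gamma$ under the symmetries are no closer to $\xi_0$ than the point itself. So the disc lies in $\CD$. Comparing $u$ with $\frac12(d(s_0)^2-|z-\xi_0|^2)$ gives $q\ge d$.

(4) Differentiating $z=\xi+d\nu$ gives $d_s=|\xi_s|\cos\psi$ and $1=|\xi_s|\sin\psi+d\,\psi_s$. We integrate the second identity and then integrate by parts:
\[
\ell=\tfrac\pi2d(0)-(\tfrac\pi2-\gamma)\rho+\int_0^\ell\big(\sin\psi+(\tfrac\pi2-\psi)\cos\psi\big)|\xi_s|\,ds\le\tfrac\pi2\big(d(0)+\xi(0)\big)=\tfrac\pi2R .
\]

(5) The harmonic function $v=-u_y-y$ vanishes on $L_0$, and $v=(q-d)\sin\psi\ge0$ on $\Gamma$. A negative minimum of $v$ would thus lie in the interior of $L_\gamma$. By symmetry, the trace-free matrix $D^2u+I$ has $e^{i\gamma}$ as an eigenvector there, say with eigenvalue $\mu$. Then $\nabla v=\mu(-\sin2\gamma,\cos2\gamma)$, whose component along $L_\gamma$ is $-\mu\sin\gamma$. At the minimum this forces $\mu=0$ and $\nabla v=0$, contradicting Hopf's lemma.
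\end{proof}

\subsection{A Maximum Principle}

Let $P=\frac12q^2+2u$. Since $P_x=u_{xy}u_y-u_{yy}u_x$, the form $y\,dP+u_y\,du$ is closed. Define $W$ on $\overline\CD$ by
\begin{equation}\label{W}
\nabla W=y\nabla P+u_y\nabla u,\qquad W(0)=0 .
\end{equation}
By symmetry, $W=0$ on $L_0$ and the normal derivative of $W$ vanishes on $L_\gamma$. On $\Gamma$ we have $\nabla u=-q\nu$ and $u_{\nu\nu}+\kappa u_\nu=-2$, so $P_\nu=-\kappa q^2$. Hence
\begin{equation}\label{Wbc}
W_\nu=q^2N,\qquad W_s=yqq_s\qquad\text{on }\Gamma .
\end{equation}

\begin{lemma}\label{lem:W}
Wherever $q\ne0$,
\begin{align}
y\Delta W&=2W_y+\frac{2|\nabla W|^2-4(y+u_y)\nabla u\cdot\nabla W}{q^2},\label{Weq}\\
y\dv\frac{\nabla W}{q^2}&=\frac2{q^2}\Big(W_y-\frac{u_y\,\nabla u\cdot\nabla W}{q^2}\Big)\le\frac{2|\nabla W|}{q^2}.\label{Wdiv}
\end{align}
\end{lemma}

\begin{proof}
Let $E=D^2u+I$. Then $\nabla P=(E+I)\nabla u$ and $\Delta P=|E|^2-2$. Taking the divergence of \eqref{W} and using $\nabla u_y\cdot\nabla u=P_y-2u_y$, we get
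\[
y\Delta W=y^2|E|^2-2y^2+2yP_y-4yu_y .
\]
By \eqref{W}, $yP_y=W_y-u_y^2$ and $yE\nabla u=\nabla W-(y+u_y)\nabla u$. As $E$ is a symmetric trace-free $2\times2$ matrix, $q^2|E|^2=2|E\nabla u|^2$. Thus
\[
y\Delta W=\frac2{q^2}\big|\nabla W-(y+u_y)\nabla u\big|^2+2W_y-2(y+u_y)^2,
\]
which is \eqref{Weq}. The equality in \eqref{Wdiv} follows from $\frac y2\nabla q^2=\nabla W-(2y+u_y)\nabla u$. The bracket in \eqref{Wdiv} is a component of the projection of $\nabla W$ orthogonal to $\nabla u$, which gives the inequality.
\end{proof}

We now bring in the Bernoulli condition. For a nodal solution, set
\begin{equation}\label{M}
M(s)=-\int_0^s y\,rr_s\,ds'=\int_0^s y\,\xi\sin\psi\,ds'=\int_{\Omega\cap\{r>r(s)\}}x\,dx\,dy .
\end{equation}
The last equality follows by integrating $\partial_x\frac12(r^2-r(s)^2)_+$ over $\Omega$. By \eqref{main}, \eqref{N} and \eqref{Wbc},
\begin{equation}\label{key}
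N=\lambda\,(M+W)\qquad\text{on }\Gamma .
\end{equation}

\begin{prop}\label{prop:nodal}
For a nodal solution, $W\ge0$ in $\overline\Omega$, $N>0$ on $(0,\ell]$, $r_s<0$ on $(0,\ell)$, and $\kappa_{ss}(0)<0$. The nodal solutions form an open subset of $\F^{-1}(0)$.
\end{prop}

\begin{proof}
Reflect $W|_\Omega$ evenly across $L_\gamma$. By the Neumann condition, the result is a $C^2$ function on the closure of $\CD\cap\{0<\theta<2\gamma\}$. It vanishes on the two straight sides and has nonnegative normal derivative on the curved side. By \eqref{Weq} and $q\ge y$, it solves an equation $\Delta W+\mathbf a\cdot\nabla W=0$ in which $\mathbf a$ is bounded away from the straight sides. The strong maximum principle and Hopf's lemma exclude a negative minimum. So $W\ge0$.

Since $\xi(0)>0$ and $\kappa(0)>0$, \eqref{M} shows that $M>0$ on $(0,\ell]$ and that $M/s^3$ has a positive limit at $s=0$. By \eqref{key}, $N\ge\lambda M>0$. Hence $\xi>0$ and $r_s<0$ on $(0,\ell)$. As $N=-\frac13\kappa_{ss}(0)s^3+o(s^3)$, we also get $\kappa_{ss}(0)<0$.

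Nearby solutions are embedded and have $\lambda>0$. Their curvatures are even in $\alpha$ and $C^2$-close to $\kappa$, so they satisfy $\kappa_\alpha<0$ on a fixed interval $(0,\delta]$. There $N>0$ by \eqref{N}. For $\delta\le\alpha\le\gamma$, we have $N>0$ by continuity.
\end{proof}

\begin{lemma}\label{lem:small}
For small $a\ne0$, the solution \eqref{local} is nodal if and only if $j=n$ and $a>0$.
\end{lemma}

\begin{proof}
The expansion of $\kappa$ in \eqref{lin} holds up to $O(a^2)$ in $C^2$. If $j=n$ and $a>0$, it gives $\kappa_\alpha<0$ on $(0,\gamma)$, since $\kappa_\alpha$ vanishes at both endpoints. So $N>0$. In general,
\[
N=aj(j-1)\int_0^\alpha\sin\alpha'\,\sin j\alpha'\,d\alpha'+O(a^2).
\]
The integral is positive at $\alpha=\pi/j$, which excludes $a<0$. If $j\ge2n$, it is negative at $\alpha=2\pi/j\le\gamma$, because the sine is increasing on $[0,\gamma]$. This excludes $a>0$ for such $j$.
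\end{proof}

\section{Uniform Regularity of the Free Boundary}\label{sec:est}

Throughout this section we consider nodal solutions, \emph{rescaled so that $R=1$}. Constants $C$ depend only on $n$.

We use two classical tools. The first is Talenti's comparison theorem \cite{Ta}, which gives
\begin{equation}\label{Tal}
\max u\le\frac{|\CD|}{2\pi},\qquad\int_\CD q^2=2\int_\CD u\le\frac{|\CD|^2}{2\pi}.
\end{equation}
The second is Rellich's identity. The tensor $\nabla u\otimes\nabla u+(2u-\frac12q^2)I$ is divergence free. It multiplies the normal by $\frac12q^2$ on $\Gamma$, and by $2u-\frac12q^2$ on $L_0$ and $L_\gamma$. Let $V=(k,\zeta(x))$, with $k$ constant and $\zeta$ Lipschitz, and suppose that $V$ has no normal component on $L_\gamma$. Testing the tensor against $V$ and against $z$, we obtain
\begin{align}
\frac12\int_\Gamma q^2\,V\cdot\nu\,ds&=\int_{L_0}\zeta\,\big(2u-\tfrac12q^2\big)\,dx+\int_\Omega\zeta'u_xu_y,\label{R1}\\
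\frac12\int_\Gamma q^2\,z\cdot\nu\,ds&=4\int_\Omega u .\label{R2}
\end{align}
In integrals over $\Gamma$ we write $dx$ for the positive measure $\sin\psi\,ds$. Regarded as a function of $x$ on $\Gamma$, $\cos\psi$ has derivative $\kappa$.

\subsection{The Area, the Speed and the Bernoulli Constant}

\begin{lemma}\label{lem:param}
We have $|\CD|\ge1/C$ and
\[
\lambda+|b|+\lambda\int_\CS q^2\,ds+\int_\CS|\kappa|\,ds\le C .
\]
\end{lemma}

\begin{proof}
Let $H=\max_\Gamma y$. Suppose that $|\CD|\to0$ along a sequence of nodal solutions. By Lemma \ref{lem:geo}(3), $\max d\to0$, and so $H\to0$ and $\rho\to0$. Fix $0\le\zeta\in C_c^\infty(0,1)$. By \eqref{R1} with $k=0$ and \eqref{Tal}, $\int_\Gamma\zeta q^2dx\to0$. Also $\int_\Gamma\zeta\kappa\,dx=-\int_\Gamma\zeta'\cos\psi\,dx$ is bounded. Thus \eqref{main} gives
\[
b\int_0^1\zeta\,dx+\frac\lambda2\Big(\int_0^1\zeta x^2dx+o(1)\Big)=O(1).
\]
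Two choices of $\zeta$ with equal integrals and different second moments show that $\lambda$ and $b$ are bounded. Then $1/d(0)=\kappa(0)\le b+\lambda/2$ is bounded, a contradiction. Hence $H\ge|\Omega|\ge1/C$.

For $\eps>0$, consider the vector field $y^4\nabla W/(q^2(W+\eps))$ on $\Omega$. It is $O(y^2)$ near $L_0$ and tangent to $L_\gamma$. Put $g=y|\nabla W|/(W+\eps)$. By \eqref{Wdiv}, the divergence of the field is at most $(y/q)^2(6g-g^2)\le9$. Its flux through $\Gamma$ is given by \eqref{Wbc} and \eqref{key}, so
\[
\lambda\int_\Gamma y^4\,\frac{M+W}{\eps+W}\,ds\le9|\Omega| .
\]
The fraction is at least $1$ where $M\ge\eps$. Letting $\eps\to0$, we find $\lambda H^5/5\le9|\Omega|$, and therefore $\lambda\le C$.

The identity $(rr_s)_s=1-\kappa\,z\cdot\nu$, together with \eqref{main} and \eqref{R2}, gives (compare \cite[Lemma 3.2]{ZZZ})
\[
\ell=\int_\Gamma\kappa\,z\cdot\nu\,ds=2b|\Omega|+2\lambda\int_\Omega(r^2-2u).
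\]
Since $\ell\le\pi/2$, this bounds $|b|$. Integrating \eqref{main} over $\CS$ and using $\int_\CS\kappa\,ds=2\pi$, we bound $\lambda\int_\CS q^2ds$, and then $\int_\CS|\kappa|\,ds$.
\end{proof}

\subsection{The Curvature}

We first record a barrier estimate that is not affected by other parts of $\CS$ passing nearby. Suppose that $|\kappa|\le1/\delta$ on $\CS$, and let $z_0\in\CS$. If $v\ge0$ satisfies $-\Delta v\le2$ in $\CD\cap B_\delta(z_0)$ and vanishes on $\CS$, then
\begin{equation}\label{barrier}
|\nabla v(z_0)|\le C\Big(\delta^{-1}\sup_{\CD\cap B_\delta(z_0)}v+\delta\Big).
\end{equation}
Indeed, the arc of $\CS$ of length $2\delta$ centered at $z_0$ cuts $B_{\delta/2}(z_0)$ into two parts, and the inner part $B'$ is disjoint from $B_\delta(z_0+\delta\nu)$. The extension of $v$ by zero satisfies $-\Delta v\le2$ weakly in $B'$. It is therefore bounded there by $(\sup v+\delta^2)(4-\delta^2|z-z_0-\frac\delta2\nu|^{-2})$, which vanishes at $z_0$.

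\begin{lemma}\label{lem:curv}
We have $|\kappa|+q\le C$ on $\CS$.
\end{lemma}

\begin{proof}
Let $K=\max|\kappa|$ and $\delta=1/K$, and let $q|_\CS$ attain its maximum $q_0$ at $z_0$. We may assume that $K$ is large. Then \eqref{main} and Lemma \ref{lem:param} give
\begin{equation}\label{Kq}
\lambda q_0^2\,\delta\ge1 .
\end{equation}
Extend $u$ by zero, write $B_\eta=B_\eta(z_0)$, and let $m(\eta)=\sup_{B_\eta}u$. We estimate $\int_0^1(m(\eta)/\eta)^2d\eta$ from both sides.

Let $\delta\le\eta\le1$. The complement of $\CD$ connects $z_0$ to infinity. By Beurling's projection theorem \cite[Chapter III]{GM}, for $0<\eta'\le\eta$ the part of $\partial(\CD\cap B_\eta)$ outside $B_{\eta'}$ has harmonic measure at most $C(\delta/\eta')^{1/2}$ at every point of $\CD\cap B_\delta$. Applying this to the harmonic function $u+\frac12|z-z_0|^2$, we get
\[
m(\delta)\le C(\delta/\eta)^{1/2}m(\eta)+C\int_0^\eta\eta'(\delta/\eta')^{1/2}d\eta'\le C\delta^{1/2}\big(\eta^{-1/2}m(\eta)+\eta^{3/2}\big).
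\]
By \eqref{barrier}, $q_0^2\delta\le C(m(\eta)^2/\eta+\eta^3)$. Integration against $d\eta/\eta$ gives
\begin{equation}\label{lower}
q_0^2\,\delta\log K\le C+C\int_0^1\Big(\frac{m(\eta)}\eta\Big)^2d\eta .
\end{equation}

In the other direction, let $V=(z-z_0)/\max(\eta,|z-z_0|)$. On $\CS$, the quantity $z_s\cdot V_s$ is nonnegative and equals $1/\eta$ in $B_\eta$. Its integral is $\int_\CS\kappa\,V\cdot\nu\,ds\le C$. So $\CS\cap B_\eta$ has length at most $C\eta$. Let $\bar u(\eta)$ be the mean of $u$ on $\partial B_\eta$, and let $q^*$ be the decreasing rearrangement of $q|_\CS$. In the sense of distributions, $\Delta u=q\,ds|_\CS-2\cdot\mathbf 1_\CD$. Hence $\bar u(0)=0$ and
\[
\bar u'(\eta)\le\frac1{2\pi\eta}\int_{\CS\cap B_\eta}q\,ds\le\frac1{2\pi\eta}\int_0^{C\eta}q^* .
\]
As $u+\frac12|z-z_0|^2$ is nonnegative and subharmonic in the plane, $m(\eta)\le C(\bar u(2\eta)+\eta^2)$. Two applications of Hardy's inequality in $L^2$ now give
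\[
\int_0^1\Big(\frac{m(\eta)}\eta\Big)^2d\eta\le C+C\int_\CS q^2\,ds .
\]
We insert this in \eqref{lower} and multiply by $\lambda$. By \eqref{Kq} and Lemma \ref{lem:param}, $\log K\le C$. The bound on $q$ then follows from \eqref{barrier} and \eqref{Tal}.
\end{proof}

\subsection{Thin Necks}

From now on we fix $K=K(n)$ such that $|\kappa|\le K$ and $\ell\ge1/K$. The second requirement can be met because the area is bounded below.

\begin{lemma}\label{lem:neck}
\begin{enumerate}
\item For $0\le s\le1/K$, we have $y\ge s/2$ and $d\ge1/(2K)$.
\item For $1/K\le s\le\ell$, we have $\cos^2\psi\le2Ky$ and $q\le Cy$.
\item $|\nabla u|+|D^2u|\le C$ in $\CD$, $|\kappa_s|\le C$ on $\CS$, and $W\le Cy$ in $\overline\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $|\psi|\le Ks$. Continue the arclength parameter past the trough. Then $y\ge0$ on $[0,2\ell]$ and $|y_{ss}|\le K$. Taylor's formula at $s$ with increment $-y_s/K$ gives the first inequality in (2).

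Let $z_0=x_0+iy_0$ be a point of $\Gamma$ with $s\ge1/K$ and $y_0\le y_1$, where $y_1$ is a small constant. The tangent at $z_0$ is nearly horizontal. So there is a constant $\eta>y_1$ such that the arc of $\CS$ through $z_0$ is a graph $y=h(x)$ with $|h'|\le\frac14$ over $|x-x_0|\le\eta$. If $n\ge3$, this arc lies in $\Gamma$, since $|h'|=\cot\gamma>\frac14$ at the trough. If $n=2$, it may continue into the mirror image of $\Gamma$. In either case
\[
G=\{|x-x_0|<\eta,\ |y|<h(x)\}\subset\CD .
\]
The function $v=2y_0^2+\frac12(x-x_0)^2-y^2$ satisfies $-\Delta v=1$ and $v\ge\frac38(x-x_0)^2$ in $G$. Hence $u\le Cv$ in $G$.

It follows that $\tilde u(\tilde z)=y_0^{-2}u(x_0+y_0\tilde z)$ is a bounded solution of $-\Delta\tilde u=2$ on the rescaled part of $G$ where $|\tilde x|<1$. This region has half-width between $\frac34$ and $\frac54$, and its upper side has bounded curvature $y_0\kappa$. The boundary $C^{1,\beta}$ estimate \cite{GT} bounds $|\nabla\tilde u|=q/y_0$ in $C^{0,\beta}$ near $\tilde z=i$. By \eqref{main}, the rescaled curvature is then bounded in $C^{0,\beta}$, and the Schauder estimate bounds $D^2\tilde u(i)=D^2u(z_0)$. Together with Lemma \ref{lem:curv}, this proves (2).

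At the remaining points of $\Gamma$, part (1) and the inequality $d\ge y$ show that inscribed discs of radius $1/C$ touch $\CS$ along an arc of fixed length around the point. The same two elliptic estimates then apply at a fixed scale. So $\nabla u$ and $D^2u$ are bounded on $\CS$, and being harmonic they are bounded in $\CD$. The last two claims follow from \eqref{main} and \eqref{W}.
\end{proof}

\begin{lemma}\label{lem:compact}
For each $\eps>0$, the nodal solutions with $\min d\ge\eps R$ form a bounded subset of $X^3\times\R$.
\end{lemma}

\begin{proof}
Here constants may depend on $\eps$, and we return to the normalization $Z'(0)=1$. By Schwarz's lemma, $\rho\le1\le R$. Since $\rho\ge\eps R$, we have $R\le1/\eps$, so the preceding bounds still apply.

Let $p(\cdot,z)$ be the Poisson kernel of $\CD$ with pole $z\in\Gamma$. Then $2\pi p(0,z)=e^{-\tau}$. Comparison with the inscribed disc at $z$ gives $2\pi p(\xi,z)\ge1/d\ge1/R$. The $\eps$-neighborhood of the segment $[0,\xi(0)]$ lies in $\CD$, so Harnack's inequality gives $e^{-\tau}\ge1/C$. On the other hand, the Green function $v=-\log|Z^{-1}|$ is at most $\log(R/r)$, and \eqref{barrier} with a small fixed $\delta$ gives $e^{-\tau}=|\nabla v|\le C$.

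Thus $|D|\tau=\kappa e^\tau-1$ is bounded, and so $\tau$ is bounded in $C^{0,\beta}$. Since $\kappa$ is uniformly Lipschitz, the same equation bounds $\tau$ in $X^1$. Lemma \ref{lem:F} completes the proof.
\end{proof}

\section{Global Bifurcation}\label{sec:glob}

\subsection{Exclusion of Loops}

\begin{prop}\label{prop:noloop}
The solution $(\tau(t),\lambda(t))$ is nodal for $0<t<t_*$.
\end{prop}

\begin{proof}
This holds for small $t$ by Lemma \ref{lem:small}. If it fails, then by Proposition \ref{prop:nodal} there is a first $t_1\in(0,t_*)$ where it does. At $t_1$ we have $\lambda\ge0$ and $N\ge0$, so either $\lambda=0$ or $N\equiv0$. In both cases $\kappa$ is constant. So $\CD$ is a disc centered at the origin, and $\tau(t_1)=0$.

For $t$ slightly less than $t_1$, the solution therefore lies on one of the curves \eqref{local}, with $a\to0$ as $t\uparrow t_1$. By Lemma \ref{lem:small}, $j=n$ and $a>0$. By continuity, the value of the curve at any small $t'>0$ is taken again at some $t''\in(t',t_1)$. Choosing $t'\notin\mathcal E$, we see from Theorem \ref{thm:BT}(3) that $\tau(t''-t')=0$. This is impossible, since $0<t''-t'<t_1$.
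\end{proof}

\subsection{The End of the Curve}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)--(iii)]
We rescale the solutions with $0\le t<t_*$ to have area $\pi$, and recover $c$ and $Q$ from \eqref{main}. Part (i) follows from Propositions \ref{prop:nodal} and \ref{prop:noloop}. By Lemma \ref{lem:param}, the normalizations $|\CD|=\pi$ and $R=1$ differ by a factor that is bounded above and below. So Section \ref{sec:est} gives all of (ii) except the bound on $1/c$. That bound will follow once we know that $\lambda>0$ in every limit.

\emph{Case (a): $t_*<\infty$.} By Lemma \ref{lem:F}, $Z(t)\to Z(t_*)$ in $C^\infty(\overline\disc)$. The limit is univalent in $\disc$ by Hurwitz's theorem, but it is not injective on $\T$. The identities and non-strict inequalities of Sections \ref{sec:nodal} and \ref{sec:est} persist at $t_*$, and $\Gamma$ lies in the closed sector $0\le\theta\le\gamma$. We have $\lambda>0$, since otherwise $\CS$ would be a circle traversed once.

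Hopf's lemma for $u\circ Z$ gives $q>0$ on $\CS$. By Lemma \ref{lem:neck}, $y>0$ on $(0,\ell]$. The proof of Lemma \ref{lem:geo}(1) then gives $0<\psi<\pi$, so $\Gamma$ is a simple arc on which $x$ is strictly decreasing. The $2n$ symmetric copies of $\Gamma$ lie in different sectors. Since $\CS$ is not simple, $\Gamma$ must touch the ray $\theta=\gamma$ at some $s\in(0,\ell)$, and all multiple points of $\CS$ arise in this way. There is a last such parameter $s_c<\ell$, because $\Gamma$ is perpendicular to the ray at $s=\ell$. The region
\begin{equation}\label{bubble}
\mathcal B=\{\rho\cos\gamma<x<x(s_c),\ h(x)<y<x\tan\gamma\}
\end{equation}
is one half of a trapped bubble.

\emph{Case (b): $t_*=\infty$.} By Proposition \ref{prop:noloop} the curve is not periodic, so its norm tends to infinity. Normalize $R=1$. Lemma \ref{lem:compact} shows that $\min d\to0$ as $t\to\infty$.

Let $t_j\to\infty$. By Section \ref{sec:est}, along a subsequence $\lambda$, $b$ and $\ell$ converge, the boundaries converge in $C^{2,\beta}$ for every $\beta<1$, and $q|_\Gamma$ and $W|_\Gamma$ converge uniformly. Equations \eqref{main} and \eqref{key} and the non-strict inequalities on $\Gamma$ pass to the limit. Since $y\le d$, Lemma \ref{lem:neck}(1) shows that in the limit $y$ has a first positive zero $s_*\in[1/K,\ell]$. Put $x_*=x(s_*)$. By Lemma \ref{lem:neck}, $\psi=\pi/2$ and $q=W=0$ at $s_*$. So $N(s_*)=1$. Moreover $y_{ss}(s_*)\ge0$, because $y\ge0$ on $[0,2\ell]$. Hence \eqref{key} and \eqref{main} give
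\begin{equation}\label{pinch}
\lambda M(s_*)=1,\qquad \kappa(s_*)=b+\frac\lambda2x_*^2\le0 .
\end{equation}
In particular $\lambda>0$. On $(0,s_*)$ we have $0<\psi<\pi$, as in Lemma \ref{lem:geo}(1).

If $s_*=\ell$, then $\gamma=\psi(\ell)=\pi/2$, so $n=2$ and $x_*=0$. Suppose that $s_*<\ell$. Since $x\ge0$ and $x_s(s_*)=-1$, we have $x_*>0$ and $r<x_*$ on $(s_*,\ell]$. By \eqref{main} and \eqref{pinch},
\begin{equation}\label{core}
-\kappa\ge\frac\lambda2\,(x_*^2-r^2+q^2)>0\qquad\text{on }(s_*,\ell].
\end{equation}
So $\psi$ decreases strictly from $\pi/2$ to $\gamma$. This forces $n\ge3$, and $y>0$ on $(s_*,\ell]$.

Thus the limit of $\Omega$ consists of a half-lobe $\Omega_+\subset\{x>x_*\}$ and, when $n\ge3$, a part $\Omega_-\subset\{x<x_*\}$ of a core with concave sides. By Lemma \ref{lem:neck}(3), the torsion functions converge to the solution of \eqref{torsion} on each piece. Its gradient is bounded, is continuous on $\overline{\Omega}_\pm\setminus\{x_*\}$, and has modulus $q$ on $\Gamma$. This proves (b).
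\end{proof}

\subsection{The Curves with Fixed Bernoulli Constant}

\begin{proof}[Proof of Corollary \ref{cor:MW}]
Take $n=mk$, and $\sigma=1$ as in \cite[Section 3]{MW}. We claim that $b<0$ in every pinched limit. For $n\ge3$ this follows from \eqref{pinch}. For $n=2$, \eqref{pinch} gives $b\le0$, and near the origin $q\le Ch(x)=O(x^2)$. If $b=0$, then \eqref{main} would give $\kappa>0$, that is $h''<0$, for small $x>0$. This is incompatible with $h(0)=h'(0)=0$ and $h\ge0$, and the claim follows.

Let $t_1$ be the smaller of $t_*$ and the first zero of $b(t)=b(\tau(t),\lambda(t))$. By the claim, $t_1<\infty$. For $0\le t<t_1$, the Riemann maps and speeds
\[
\widetilde Z(t)=b(t)Z(t),\qquad\tilde c(t)=\pm\big(\lambda(t)/b(t)^3\big)^{1/2}
\]
give embedded solutions with Bernoulli constant $1$. Rotating them by $\pi/n$ gives the half of the curve that starts with $a<0$ in \eqref{local}. By Lemma \ref{lem:F}, all $C^j$ norms of $\widetilde Z$ are bounded on $[0,t_1]$. If $b(t_1)=0$, then $\widetilde Z\to0$ as $t\uparrow t_1$, and $|\tilde c|\to\infty$ because $\lambda(t_1)>0$. Otherwise $t_1=t_*$ and the limit has bubbles. In both cases the chord-arc constant $\sup_{w\neq w'\in\T}|w-w'|/|\widetilde Z(w)-\widetilde Z(w')|$ tends to infinity.

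We have thus continued the local curve of \cite{MW} analytically, in both directions, up to the boundary of the open set in which they work. Such a continuation is unique up to reparametrization (\cite{CSV}; see \cite[Theorem 5.1]{MW}), so it is their global curve. The last assertion follows from Theorem \ref{thm:main}(iv), which we prove next.
\end{proof}

\section{The Type of Contact}\label{sec:type}

\subsection{Few Lobes}

We show that case (a) is impossible for $n=2,3$. For $n=2$ it would give $x(s_c)=0=x(\ell)$, whereas $x$ is strictly decreasing.

Let $n=3$ and suppose that (a) occurs. We compare the forces acting on a lobe and on a bubble. Normalize the limit so that $|\CD|=\pi$, denote values at $s_c$ by the subscript $c$, and put $\eps=r_c$ and $\mathbf e=e^{i\gamma}$. At $s_c$ the arc touches the ray from within the sector, so $\psi_c=\gamma+\pi/2$ and $\kappa_c\ge0$. Consequently
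\[
N_c\le\tfrac12,\qquad x_c=\tfrac12\eps,\qquad y_c=\tfrac{\sqrt3}2\eps,\qquad\xi_c=2\eps,\qquad q_c\ge d_c=\sqrt3\,\eps .
\]
The droplet contains three disjoint discs of radius $d_c$, so $\eps\le\frac13$.

Multiply \eqref{main} by $\nu\cdot\mathbf e=\cos(\psi-\gamma)$ and integrate over $[s_c,\ell]$. The divergence theorem on the region \eqref{bubble} gives
\[
1=\lambda\Big(\int_{\mathcal B}z\cdot\mathbf e+F\Big),\qquad F=\frac12\int_{s_c}^\ell q^2\,\nu\cdot\mathbf e\,ds .
\]
With \eqref{key} and $N_c\le\frac12$, this yields
\begin{equation}\label{force}
M_c+W_c\le\frac12\int_{\mathcal B}z\cdot\mathbf e+\frac12F .
\end{equation}

Let $\zeta=1$ for $x\le x_c$, let $\zeta=0$ for $x\ge x_c+\frac12$, and let $\zeta$ be linear in between. Apply \eqref{R1} to $V=(\frac12,\frac{\sqrt3}2\zeta)$. By \eqref{Wbc}, $\frac12\int_0^{s_c}q^2y_s\,ds=\frac12y_cq_c^2-W_c$. We obtain
\[
F=\tfrac{\sqrt3}2J+\tfrac12W_c-\tfrac14y_cq_c^2,\qquad
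J=\int_{L_0}\zeta\big(2u-\tfrac12q^2\big)dx+\int_\Omega\zeta'u_xu_y-\frac12\int_{\Gamma\cap\{x>x_c\}}\zeta q^2dx .
\]

Since $r$ is monotone on $\Gamma$, circles about the origin meet $\Omega$ in arcs $0<\theta<\Theta(r)\le\gamma$. By the concavity of the sine and $|\Omega|=\gamma/2$,
\[
\int_\Omega x=\int_0^R r^2\sin\Theta\,dr\ge\frac{\sin\gamma}\gamma\int_\Omega r\ge\frac{\sin\gamma}3=\frac{\sqrt3}6 .
\]
The sets $\mathcal B$ and $\Omega\cap\{r<\eps\}$ are disjoint subsets of $\{r<\eps,\ 0<\theta<\gamma\}$, on which $\frac12z\cdot\mathbf e\le x$. By \eqref{M}, it follows that $M_c-\frac12\int_{\mathcal B}z\cdot\mathbf e\ge\frac{\sqrt3}6(1-\eps^3)$. Moreover $W_c\ge0$ and $\frac18y_cq_c^2\ge\frac{3\sqrt3}{16}\eps^3\ge\frac{\sqrt3}6\eps^3$. So \eqref{force} gives $J\ge\frac23$.

On the other hand, \eqref{Tal} gives $2u\le1$ and $\int_\Omega q^2\le\pi/12$. Therefore
\[
J\le\frac\eps2+\frac14+\frac\pi{12}-\frac12\int_{\Gamma\cap\{x>x_c\}}\zeta q^2dx .
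\]
As $\frac14+\frac\pi{12}<0.512$, this forces $\eps>0.3$. On the part of $\Gamma$ with $x_c\le x\le\xi_c$, we have $\xi\ge\xi_c\ge x$, and so
\[
q\ge|z-\xi|\ge|z-\xi_c|\ge d_c .
\]
Since $d_c^2>0.27$ and $\xi_c-x_c>0.45$, the subtracted term exceeds $\frac12\cdot0.27\cdot0.24>0.03$. Hence $J<\frac16+0.512-0.03<\frac23$, a contradiction.

\subsection{Many Lobes}

Let $n\ge250$, so that $\gamma<0.0126$, and suppose that (b) occurs. Rescale a pinched limit so that $x_*=1$. By \eqref{pinch} and \eqref{M}, $1/\lambda=\int_{\Omega_+}x$. The identities \eqref{R1} and \eqref{R2} hold on $\Omega_+$ and $\Omega_-$ separately, as one sees by cutting off the cusp with a short vertical segment. We show that the lobe and the core impose incompatible bounds on $\lambda$.

\emph{The lobe.} Put $H=\gamma R$, $A=(R-1)/2$ and $\bar x=(R+1)/2$. On $\Omega_+$ we have $y\le H$. Thus $1/\lambda\le2A\bar xH$, and $u\le H^2-y^2$ by comparison. By \eqref{R1} with $V=(0,1)$, the integral of $q^2dx$ over $\Gamma\cap\{x>1\}$ is at most $8AH^2$. Since $(\cos\psi)_x=\kappa$ and $q\ge y$, equation \eqref{main} gives
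\[
3\ge\int_{\bar x}^R\kappa\,dx-\int_1^{\bar x}\kappa\,dx
=\frac\lambda2\int_1^R\operatorname{sgn}(x-\bar x)\,(x^2+y^2-q^2)\,dx\ge\lambda\,(\bar xA^2-4AH^2).
\]
Hence $A\le6H+4H^2/\bar x\le(6+8\gamma)\gamma R$, and so $R-1=2A<0.154R$. It follows that $R<1.183$ and
\begin{equation}\label{lobe}
1/\lambda\le0.154\,\gamma R^3<0.26\,\gamma<0.0033 .
\end{equation}

\emph{The core.} Integrating \eqref{core} over $[s_*,\ell]$, we get
\[
\frac\pi2\ge\frac\lambda2\int_\rho^1(1-r^2)\,dr\ge\frac\lambda3(1-\rho)^2 .
\]
By \eqref{lobe}, $\rho>\frac78$. Next we integrate $(rr_s)_s=1-\kappa\,z\cdot\nu$ over the same arc. Its length is at least $1-\rho$, and $rr_s$ goes from $-1$ to $0$. Also $z\cdot\nu\ge0$ there, because $\gamma\le\psi\le\pi/2$. Using \eqref{core}, \eqref{R2} and $u\ge\frac12(\rho^2-r^2)$, we find
\[
\rho\ge-\int_{s_*}^\ell\kappa\,z\cdot\nu\,ds\ge\frac\lambda2\int_{s_*}^\ell q^2\,z\cdot\nu\,ds=4\lambda\int_{\Omega_-}u\ge\frac{\lambda\gamma\rho^4}2 .
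\]
Thus $1/\lambda\ge\frac12(\frac78)^3\gamma>0.33\,\gamma$, contradicting \eqref{lobe}. This completes the proof of Theorem \ref{thm:main}.\qed

\begin{thebibliography}{99}

\bibitem{BJL} P. Baldi, V. Julin and D. A. La Manna, \emph{Liquid drop with capillarity and rotating traveling waves}, Arch. Ration. Mech. Anal. \textbf{250} (2026), no.~1, 4.

\bibitem{BT} B. Buffoni and J. Toland, \emph{Analytic Theory of Global Bifurcation}, Princeton University Press, 2003.

\bibitem{CD} A. Chernyavsky and S. Dyachenko, \emph{Dynamics of 2D fluid in bounded domain via conformal variables}, Stud. Appl. Math. \textbf{152} (2024), 837--846.

\bibitem{CSV} A. Constantin, W. Strauss and E. V\u{a}rv\u{a}ruc\u{a}, \emph{Global bifurcation of steady gravity water waves with critical layers}, Acta Math. \textbf{217} (2016), 195--262.

\bibitem{Cr} G. D. Crapper, \emph{An exact solution for progressive capillary waves of arbitrary amplitude}, J. Fluid Mech. \textbf{2} (1957), 532--540.

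\bibitem{Dy} S. A. Dyachenko, \emph{Traveling capillary waves on the boundary of a fluid disc}, Stud. Appl. Math. \textbf{148} (2022), 125--140.

\bibitem{GM} J. B. Garnett and D. E. Marshall, \emph{Harmonic Measure}, Cambridge University Press, 2005.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{Ka} B. Kawohl, \emph{On the location of maxima of the gradient for solutions to quasilinear elliptic problems and a problem raised by Saint Venant}, J. Elasticity \textbf{17} (1987), 195--206.

\bibitem{KN} G. Keady and J. Norbury, \emph{On the existence theory for irrotational water waves}, Math. Proc. Cambridge Philos. Soc. \textbf{83} (1978), 137--157.

\bibitem{LS1} G. La Scala, \emph{Two-dimensional capillary liquid drop: Craig--Sulem formulation on $\mathbb T^1$ and bifurcations from multiple eigenvalues of rotating waves}, arXiv:2505.11650.

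\bibitem{LS2} G. La Scala, \emph{2D capillary liquid drops with constant vorticity: rotating waves existence and a conditional energetic stability result for rotating circles}, arXiv:2603.05458.

\bibitem{MW} G. Moon and Y. Wu, \emph{Global bifurcation of steady surface capillary waves on a 2D droplet}, arXiv:2407.16794 (version of July 2024).

\bibitem{Ok} H. Okamoto, \emph{Uniqueness of Crapper's pure capillary waves of permanent shape}, J. Math. Sci. Univ. Tokyo \textbf{12} (2005), 67--75.

\bibitem{Pa} L. E. Payne, \emph{Bounds for the maximum stress in the Saint Venant torsion problem}, Indian J. Mech. Math., special issue (1968), 51--59.

\bibitem{Ta} G. Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{3} (1976), 697--718.

\bibitem{ZZZ} Y. Zhang, X. Zhang and J. Zhu, \emph{Global bifurcation of rotating capillary waves on a two-dimensional drop with vorticity}, arXiv:2612.40410.

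\end{thebibliography}

\end{document}
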